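\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Non-uniqueness for supercritical waves]{Non-uniqueness in the energy space for energy supercritical waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the defocusing wave equation $\partial_t^2u-\Delta u+|u|^{p-1}u=0$. For every $d\ge3$ and every $p>\frac{d+2}{d-2}$, there is a dense set of finite energy data each of which has a continuum of weak solutions satisfying the energy inequality. If $(d-3)p<d+1$, and so for all $p>5$ in three dimensions, we obtain distinct solutions which are strongly continuous and conserve the energy. The proof combines a parametric resonance for a forced equation with high frequency beams which reproduce the force.
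\end{abstract}
\maketitle

\section{Introduction}

This paper is about the uniqueness of real-valued solutions of
\begin{equation}\label{wave}
\Box u+f(u)=0\quad\mbox{in}\quad\R_+\times\R^d,\qquad f(u)=|u|^{p-1}u,
\end{equation}
where $\Box=\partial_t^2-\Delta$ and the power is energy supercritical:
\begin{equation}\label{super}
d\ge3,\qquad p>p_c:=\frac{d+2}{d-2}.
\end{equation}
The basic example is $\Box u+u^7=0$ in three dimensions. The energy and the energy space are
$$
E(u(t))=\int_{\R^d}\frac{|\nabla_{t,x}u|^2}2+\frac{|u|^{p+1}}{p+1}\,dx,\qquad \cE=(H^1\cap L^{p+1})\times L^2 .
$$

\begin{defi}
\begin{itemize}
\item A {\it weak solution} is a distributional solution of \eqref{wave} such that $(u,\partial_tu):[0,\infty)\to\cE$ is weakly continuous and $E(u(t))\le E(u(0))$ for all $t\ge0$.
\item It is {\it conservative} on $[0,T)$ if $(u,\partial_tu)\in C([0,T);\cE)$ and $E(u(t))=E(u(0))$ for $t<T$.
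\end{itemize}
\end{defi}

We first review what is known. Weak solutions exist for all data in $\cE$ and all $p>1$, by Segal \cite{Se} and Strauss \cite{St}. For $p<p_c$ they are unique, by Ginibre and Velo \cite{GV}. For $p=p_c$, global well-posedness is due to Shatah and Struwe \cite{SS}; see \cite{MP} for the uniqueness of weak solutions. For $p>p_c$, a weak solution agrees with a smooth one as long as the latter exists \cite{Str}. Smooth real solutions were recently shown to blow up for certain $p$ and $d\ge4$ \cite{CIP,SWZ}.

Norm inflation, instability and loss of regularity were established in \cite{CCT,Le1,Le2}. The closest earlier result is the ill-posedness theorem of Ibrahim, Majdoub and Masmoudi \cite[Theorem 2.1]{IMM}. For general supercritical nonlinearities, they find data $(\varphi_k,0)$ of bounded energy and times $t_k\to0$ such that $\|\nabla\varphi_k\|_{L^2}\to0$ and $\|\partial_tu_k(t_k)\|_{L^2}\gtrsim1$. By the energy inequality, such data cannot tend to zero in $\cE$. That theorem therefore concerns the weaker topology of $H^1\times L^2$, and well-posedness in the energy space is listed in \cite{IMM} as an open problem. None of these works produces two solutions with the same data. The non-uniqueness results of \cite{Ch,QZ} for semilinear equations lie below the energy regularity, and in the wave map example of \cite{Wi} one solution violates the local energy inequality. To our knowledge, the uniqueness of weak solutions has remained open for every pair $(d,p)$ in \eqref{super}. We show that it fails for all of them.

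The proof has two parts. First we allow a force, and choose a discretely self-similar solution $\bar v$ of $\Box\bar v+f(\bar v)+g=0$ which is unstable by parametric resonance. Deducing non-uniqueness from a self-similar instability is the idea of Jia and \v Sver\'ak \cite{JS}, and using a force for this purpose is that of \cite{Vi,ABC}. Linear non-uniqueness caused by oscillating coefficients goes back to \cite{CJS}. Then we remove the force. A rapidly oscillating beam of amplitude $a$, with a suitable spiky profile, acts on the rest of the solution as the force $\pm a^p$, and these forces span a dense subspace. The beams have large energy, but when $p>p_c$ the energies of their copies at small scales are summable. This step uses nonlinear geometric optics \cite{JMR}, and is related to control by fast oscillations \cite{AS} and to backreaction in general relativity \cite{HL}. Data with structure at infinitely many scales also underlie the Navier--Stokes constructions \cite{CP,HQSZ}.

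Section 2 contains the statements and Section 3 the tools. The beams are constructed in Section 4, and the theorems are proved in Section 5. We write $A\lesssim B$ if $A\le CB$, and $\Box^{-1}$ for the retarded solution operator.

\section{Main results}

Set
$$
\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha,\qquad\gamma=s_c-1 .
$$
The condition $p>p_c$ means that $\gamma>0$. We call {\it profile} a pair $\varphi=(\varphi_0,\varphi_1)$ of smooth functions on $\R^d\setminus\{0\}$ such that
$$
\varphi_0(x)=2^{\alpha}\varphi_0(2x),\qquad\varphi_1(x)=2^{\alpha+1}\varphi_1(2x).
$$
If $\zeta\in C_c^\infty(\R^d)$, then $\zeta\varphi$ belongs to $\cE$, and to $H^s\times H^{s-1}$ for every $s<s_c$.

\subsection{Weak solutions}
Our main result covers the whole supercritical range.

\begin{thm}\label{main}
Assume \eqref{super}. There is a profile $\varphi$ with the following property. If $(u_0,u_1)\in\cE$ coincides with $\varphi$ near the origin, then for every $T>0$ there is a continuum of weak solutions with data $(u_0,u_1)$ whose restrictions to $[0,T)$ are pairwise distinct.
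\end{thm}

Let $\zeta\in C_c^\infty$ equal $1$ near $0$, and let $\zeta_\eps=\zeta(\cdot/\eps)$. By Hardy's inequality, $(1-\zeta_\eps)(u_0,u_1)+\zeta_\eps\varphi\to(u_0,u_1)$ in $\cE$ for every $(u_0,u_1)\in\cE$. This gives the following.

\begin{cor}
Assume \eqref{super}. The data for which uniqueness fails on every time interval $[0,T)$ are dense in $\cE$. They include compactly supported data of arbitrarily small energy which are smooth away from one point.
\end{cor}

\subsection{Conservative solutions}
The next theorem shows that loss of energy is not the cause of non-uniqueness. It applies in every dimension to the powers just above $p_c$, and in three dimensions to all $p>5$.

\begin{thm}\label{strong}
Assume \eqref{super} and $(d-3)p<d+1$. Let $(u_0,u_1)=\zeta\varphi$, where $\zeta\in C_c^\infty$ is radial and equals $1$ near $0$. There are arbitrarily small $T>0$ for which the solutions in Theorem \ref{main} can be chosen conservative on $[0,T)$. If $d=3$, they also satisfy
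\begin{equation}\label{typeI}
|u(t,x)|\le C(t+|x|)^{-\alpha},\qquad0<t<T.
\end{equation}
\end{thm}

\begin{rem}
Let $d=3$. By \eqref{typeI}, our solutions belong to the Lorentz space $L^{2(p-1),\infty}_{t,x}$, whereas the $L^{4/3}$--$L^4$ Strichartz estimate gives uniqueness in $L^{2(p-1)}_{t,x}$. Moreover, the translates $u(\tau+\cdot)$ of two of them are bounded solutions whose data have the same limit in $\cE$ as $\tau\to0$. So the flow on bounded data has no continuous extension to $\cE$.
\end{rem}

\begin{rem}
When $(d-3)p\ge d+1$, we do not prove that our solutions on $\R^d$ conserve the energy. On $\T^d$ one can add dummy variables to the solutions of Theorem \ref{strong}. This gives distinct conservative solutions for all $p>p_c$, except possibly $p=\frac{k+2}{k-2}$ with $3\le k<d$. Unlike \cite{IMM}, we do not treat general nonlinearities or the case $d=2$.
\end{rem}

The table summarizes the situation in $\cE$, for $d\ge3$.
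\begin{center}\small
\begin{tabular}{|c|c|c|}
\hline
$p\le p_c$&$p>p_c$, $(d-3)p<d+1$&$(d-3)p\ge d+1$\\
\hline
globally well posed&non-unique&non-unique\\
\cite{GV,SS}&conservative solutions&weak solutions\\
\hline
\end{tabular}
\end{center}

\section{Background material}

\subsection{Function spaces}
Write $x=(x_1,x')$ and $\rho=t+|x|$. If $p\ne2$, all functions in the construction are {\it symmetric}, that is, invariant under the rotations of $x'$, and we set
$$
d_0=2,\qquad r=|x'|,\qquad y=(x_1,r).
$$
If $p=2$, which forces $d\ge7$, we impose no symmetry and set $d_0=d$, $y=x$, $r=\rho$.

We fix an exponent $m$. If $(d-3)p\ge d+1$, in particular if $p=2$, we take $m=2$. Otherwise we take $m>2$ so large that there is a $\sigma$ with
\begin{equation}\label{sigma}
\max\Big(p\beta,\frac{d-2}m\Big)<\sigma<\nu+\frac2{m'},\qquad\nu:=\frac{d-3}2,\quad\beta:=\nu+\frac1m .
\end{equation}
Solutions and forces are rescaled by
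$$
v^{(j)}(t,x)=2^{j\alpha}v(2^jt,2^jx),\qquad G^{[j]}(t,x)=2^{j(\alpha+2)}G(2^jt,2^jx).
$$
Let $\cA=\{t\ge0,\ \frac12<\rho\le1\}$. The spaces $X$, $Y$, $Y_*$ of functions on $\R_+\times\R^d$ have the norms
\begin{gather*}
\|v\|_X=\sup_{0<t<R}R^{-\gamma}\big\||\nabla_{t,x}v(t)|+R^{-1}|v(t)|\big\|_{L^2(|x|<R-t)},\\
\|G\|_Y=\sup_{j\in\Z}\|G^{[j]}\|_{L^m(\cA)},\qquad\|G\|_*=\sum_{j\in\Z}\|G^{[j]}\|_{L^m(\cA)} .
\end{gather*}
They are invariant under these rescalings. Since $\gamma>0$,
\begin{equation}\label{L1L2}
\|G\|_{L^1_tL^2_x(\rho<R)}\lesssim R^\gamma\|G\|_Y .
\end{equation}
Let $X_B$ be the closed ball of radius $B$ in $X$, with the topology of $L^2_{\rm loc}$. It is compact. For every compact set $K\subset\{r>0\}$, Sobolev's inequality in $d_0$ dimensions gives
\begin{equation}\label{offaxis}
\{|v|+|v|^{p-1}:v\in X_B\}\ \mbox{ is bounded in $L^{m_1}(K)$ for some $m_1>m$.}
\end{equation}
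When $p\ne2$, $X_B$ is in fact bounded in $L^q(K)$ for all $q<\infty$.

\subsection{The truncated equation}
Define $f_M$ by $f_M(0)=0$ and $f_M'(u)=p\min(|u|,M)^{p-1}$. This function is Lipschitz. Hence the equation $\Box u+f_M(u)=0$ is globally well posed in $H^1\times L^2$, conserves its energy and has finite speed of propagation. We use the compactness argument of Strauss \cite{St} in the following form.

\begin{lem}\label{compact}
Let $M_n\to\infty$ and $t_n\to0^+$. Let $u_n$ solve $\Box u_n+f_{M_n}(u_n)=0$ for $t\ge t_n$, with $(u_n,\partial_tu_n)(t_n)\to(u_0,u_1)$ in $\cE$. Then a subsequence converges in $L^2_{\rm loc}(\R^d)$, locally uniformly in $t>0$, to a weak solution with data $(u_0,u_1)$.
\end{lem}

Indeed, the truncated energies are at most $E(u_0,u_1)+o(1)$. They control $\int u_nf_{M_n}(u_n)$, so that $f_{M_n}(u_n)$ is equi-integrable.

\subsection{Oscillating second order ODE}
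Put $\mu=d-\alpha+\frac12$.

\begin{lem}\label{ode}
There is a smooth radial function $\bar v\ge0$ on $\{t>0\}$, supported in $\{|x|\le8t\}$, with $\bar v^{(1)}=\bar v$ and the following properties.
\begin{enumerate}
\item[1)] $\bar v^{p-2}|\partial_t\bar v|\lesssim t^{-3}$ where $\bar v>0$.
\item[2)] On $\{|x|\le3t\}$, $f'(\bar v)$ is a function $V(t)$ of $t$ alone.
\item[3)] The equation $\phi''+V\phi=0$ has solutions $\phi_\pm$ such that
\begin{gather*}
\phi_+(2t)=-2^\mu\phi_+(t),\qquad\phi_-(2t)=-2^{1-\mu}\phi_-(t),\\
\phi_-(1)=0,\qquad\phi_-'(1)=-1,\qquad\phi_-\phi_+'-\phi_-'\phi_+=1 .
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
For $\frac12\le t\le1$ let $\bar v=(b(t)\zeta(x))^N$. Here $N$ is an integer with $N(p-1)\ge1$, $0\le b\in C_c^\infty(\frac12,1)$, and $\zeta\ge0$ is a radial cutoff equal to $1$ for $|x|\le3$ and to $0$ for $|x|\ge4$. Extend $\bar v$ by scaling. Then 1) and 2) hold, and $V(t)=4V(2t)$.

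The matrix sending $(\phi,t\phi')(\frac12)$ to $(\phi,t\phi')(1)$ has determinant $2$. Its trace is $3$ if $b=0$, and it tends to $3-\frac34\kappa$ when $V$ tends to the measure $\kappa\delta_{3/4}$ on $[\frac12,1]$. By continuity, some $b$ gives the trace $-2^\mu-2^{1-\mu}$. The eigenvectors yield $\phi_\pm$. As $\phi_-$ changes sign, it has a zero $t_*$. We replace $\bar v$ by $t_*^\alpha\bar v(t_*t,t_*x)$ and normalize $\phi_\pm$.
\end{proof}

\subsection{Some technical lemmas}
The next two lemmas are needed only for Theorem \ref{strong}. Assume \eqref{sigma}, and put
$$
\Theta=\rho^{-\alpha}(\rho/r)^\beta,\qquad\|G\|_{m,\sigma}=\sup_j\|r^\sigma G^{[j]}\|_{L^m(\cA,\,dt\,dy)} .
$$
Note that $\|G\|_{m,\sigma}\lesssim\|G\|_Y$, because $\sigma m\ge d-2$.

\begin{lem}\label{kernel}
For symmetric $G$ we have $|\Box^{-1}G|\lesssim\|G\|_{m,\sigma}\Theta$. If $d=3$, we also have $|\Box^{-1}G|\lesssim\|G\|_{\infty,\sigma}\rho^{-\alpha}$.
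\end{lem}

\begin{proof}
The retarded fundamental solution is $c\chi_+^{(1-d)/2}(t^2-|x|^2)$, $t>0$ \cite[Section 6.2]{Ho}. Averaging over rotations, with analytic continuation in the exponent, gives
$$
\Box^{-1}G(t,y)=c\,r^{\frac{1-d}2}\int_{t'<t}k(Q)\,G(t',y')\,r'^{\,\nu}\,dt'dy',
$$
where $y'=(x_1',r')$ and
$$
Q=1+\frac{|y-y'|^2-(t-t')^2}{2rr'},\qquad k(Q)=\int\chi_+^{\frac{1-d}2}(s-Q)\,(1-s^2)_+^{\frac{d-4}2}\,ds .
$$
Thus $k$ is a derivative of order $\frac{d-3}2$ of $(1-s^2)_+^{(d-4)/2}$. It vanishes for $Q>1$, is $O(|Q\mp1|^{-1/2})$ near $\pm1$, and is $O(|Q|^{(1-d)/2})$ at $-\infty$. Hence $k\in L^{m'}$. If $d=3$, then $k=(1-Q^2)_+^{-1/2}\in L^1$, and the argument below also applies with $m=\infty$.

By scaling we may take $(t,x)\in\cA$. Only the pieces $G_i=G1_{2^{-i}\cA}$ with $i\ge0$ contribute. At fixed $y'$ we have $|dt'|=rr'|dQ|/(t-t')$. On the support of the integrand $t-t'\ge|y-y'|$, and $t-t'\gtrsim1$ if $i\ge3$. So, for fixed $r'$,
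$$
\iint_{2^{-i}\cA}|k(Q)|^{m'}dt'dx_1'\lesssim2^{-i}rr'\Lambda_i,
$$
with $\Lambda_i=\log(4/|r-r'|)$ for $i\le2$ and $\Lambda_i=1$ otherwise. By H\"older's inequality and $\sigma<\nu+2/m'$,
\begin{align*}
|\Box^{-1}G_i|&\lesssim r^{-\beta}2^{-i/m'}\int_0^{2^{-i}}r'^{\,\nu+1/m'}\Lambda_i^{1/m'}\|G_i(\cdot,r')\|_{L^m(dt'dx_1')}\,dr'\\
&\lesssim r^{-\beta}2^{-i(\nu+1-\alpha)}\|G\|_{m,\sigma}.
\end{align*}
Since $\nu+1-\alpha=\gamma+\frac12>0$, we can sum over $i$.
\end{proof}

\begin{lem}\label{conserv}
Let $d\ge4$ and $0<\kappa\le\frac12$. Let $u\in H^1_{\rm loc}(\Omega)$ solve \eqref{wave} in an open set $\Omega\subset\R^{1+d}$, with $|u|^{p-1}\lesssim r^{-2+2\kappa}$ locally. Then $(\zeta u,\partial_t(\zeta u))\in C(\R;\cE)$ for all $\zeta\in C_c^\infty(\Omega)$, and the local energy identity holds in $\Omega$.
\end{lem}

\begin{proof}
By Hardy's inequality in $x'$, $u/r\in L^2_{\rm loc}$. So $\tilde u=\zeta u$ equals $\Box^{-1}(G_0-G_1)$, where $G_0=[\Box,\zeta]u\in L^2$ and $G_1=\zeta f(u)$ satisfies $rG_1\in L^2$. Let $\|\cdot\|$ be the norm of $L^2(e^{-2t}dt\,dx)$, and let $D_hu=u(t+h)-u(t)$ for small $h$.

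Kato and Yajima \cite{KY} proved that $r^{-1}(-\Delta_{x'}-z)^{-1}r^{-1}$ is bounded on $L^2(\R^{d-1})$ uniformly in $z\notin[0,\infty)$, when $d-1\ge3$. By the resolvent identity, $r^{-1}(-\Delta_{x'}-z)^{-1}$ then has norm $O(|{\rm Im}\,z|^{-1/2})$. Take the Fourier transform in $(t,x_1)$, so that $z=(\tau-i)^2-\xi_1^2$. Using the first bound for $|\tau|\le1$ and the second for $|\tau|\ge1$ in the case of $G_0$, we get
$$
\|r^{-1}\Box^{-1}G\|\lesssim\|rG\|,\qquad\|r^{-1}D_h\Box^{-1}G_0\|\lesssim|h|^{1/2}.
$$
The hypothesis and the bound $\|D_h\tilde u\|\lesssim|h|$ give
$$
\|rD_hG_1\|\lesssim\|r^{-1+2\kappa}D_h\tilde u\|+|h|\lesssim\|r^{-1}D_h\tilde u\|^{1-2\kappa}|h|^{2\kappa}+|h| .
$$
It follows that $\|r^{-1}D_h\tilde u\|\lesssim|h|^{1/2}$. Then, with $z_1=\Box^{-1}G_1$,
\begin{equation}\label{incr}
\|r^{-1}D_hz_1\|\lesssim\|rD_hG_1\|\lesssim|h|^{\frac12+\kappa},\qquad\|r^{-1+\kappa}D_h\tilde u\|^2\lesssim|h|^{1+\kappa}.
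\end{equation}

Let a subscript $\eps$ denote mollification in time. By \eqref{incr} and the linear energy identity, the energy of $z_{1,\eps}-z_{1,\eps/2}$ is $O(\eps^{2\kappa})$, locally uniformly in time. Hence $(\tilde u,\partial_t\tilde u)$ is continuous in $H^1\times L^2$. Continuity in $L^{p+1}$ follows from the hypothesis and Hardy's inequality. Finally, $u_\eps$ satisfies the local energy identity up to the error $(f(u_\eps)-f(u)_\eps)\partial_tu_\eps$. This error is bounded by $C\eps^{-2}r^{-2+2\kappa}\int_{|h|<\eps}|D_hu|^2dh$, which is $O(\eps^\kappa)$ in $L^1_{\rm loc}$ by \eqref{incr}.
\end{proof}

\section{High frequency beams}

In this section we show that any discretely self-similar force can be imitated by waves issued from the initial data.

\begin{defi}
A force $g\in Y$ is {\it realizable} if, for all $B,\eps>0$, there are a symmetric profile $\varphi$, a constant $C$ and a map $Z:X_B\to X$ such that the following holds for all $v,v'\in X_B$.
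\begin{enumerate}
\item[(Z1)] We have $\|Z[v]\|_X\le C$ and $|Z[v]|\le C\rho^{-\alpha}$, and $Z[v]=0$ for $r<\rho/C$. The map $Z$ is continuous from $X_B$ to $C(\{t\ge0,\ \rho>0\})$, with locally uniform convergence.
\item[(Z2)] The pair $(Z[v],\partial_tZ[v])(t)$ is continuous in $\cE_{\rm loc}$, and it tends to $\varphi$ as $t\to0$, uniformly in $v$.
\item[(Z3)] $|Z[v]-Z[v']|\le\eps\rho^{-\alpha}$.
\item[(Z4)] $\|\Box Z[v]+f(v+Z[v])-f(v)-g\|_Y\le\eps$.
\end{enumerate}
\end{defi}

The point of the definition is that the data $\varphi$ do not depend on $v$.

\begin{prop}\label{real}
Every $g\in Y$ with $g^{[1]}=g$ is realizable.
\end{prop}

\subsection{Tubes}
Consider a ray $t\mapsto(t,y+t\omega)$, $t\ge0$, with $\omega\in S^{d_0-1}$. We call it {\it admissible} if $y\cdot\omega\ne0$ and, when $p\ne2$, the $r$-components of $y$ and $\omega$ are positive.

Fix $y_0\in\R^{d_0}$ and define coordinates $(t,s,\omega)$ by $y=y_0+(t+s)\omega$. Thus $s=|y-y_0|-t$. Suppose that $s_*>0$ and that the ray $(s,\omega)=(s_*,\omega_*)$ is admissible. A {\it tube} is a set $\cT=\{t\ge0,\ (s,\omega)\in O\}$, where $O$ is a sufficiently small neighborhood of $(s_*,\omega_*)$. On $\cT$ we have $r\approx\rho\approx1+t$.

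{\it The dilates $2^k\cT$, $k\in\Z$, are pairwise disjoint.} Otherwise there would be rays $(y,\omega)$ and $(y',\omega')$ of $\cT$, and $k\ge1$, with $y+t\omega=2^ky'+t\omega'$. Since $(\omega-\omega')\cdot(\omega+\omega')=0$, this gives
$$
y\cdot(\omega+\omega')=2^ky'\cdot(\omega+\omega').
$$
This is impossible for small $O$, as both scalar products are close to the same nonzero number.

Put
$$
J=r^{\frac{d-d_0}2}|y-y_0|^{\frac{d_0-1}2},\qquad Lb=2J^{-1}(\partial_t+\omega\cdot\nabla_y)(Jb).
$$
We have $\Delta=\Delta_y+\frac{d-d_0}r\partial_r$, and the gradient of $s$ is null. Hence, for any smooth $b(t,x,\theta)$,
\begin{equation}\label{wkb}
\Box\big[b(t,x,\lambda s)\big]=\big(\Box b-\lambda L\partial_\theta b\big)\big|_{\theta=\lambda s}.
\end{equation}
If $b(t,x)$ is smooth and supported in $\cT$, and $Jb$ is constant along the rays for large $t$, then
\begin{equation}\label{decay}
|b|+|\nabla_{t,x}b|+\rho^2|\Box b|\lesssim\rho^{-\frac{d-1}2}.
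\end{equation}
Indeed, by \eqref{wkb} the derivatives of $Jb$ in $s$ drop out of $\Box b$, and each derivative of $J$ or $\omega$ gains a factor $\rho^{-1}$.

An {\it amplitude} is a function $a=A(s,\omega)/J$ with $0\le A\in C_c^\infty(O)$. It satisfies $La=0$ and $a^p\in Y_*$.

\subsection{The force of one beam}

\begin{lem}\label{beam}
Let $a$ be an amplitude and $g_0=\pm a^p$. Then $\sum_{k\in\Z}g_0^{[k]}$ is realizable.
\end{lem}

\begin{proof}
Fix $B$ and $\eps$. For a function $e$ on $\cT$, which may depend on $v\in X_B$ and on $\theta\in\T=\R/\Z$, set
$$
|||e|||=\sum_j\ \sup_{v\in X_B}\Big\|\sup_\theta|e^{[j]}|\Big\|_{L^m(\cA)} .
$$
Only indices $j\ge j_0$ occur. Let $b$ be supported in $\cT$ with $|b|\lesssim\rho^{-(d-1)/2}$. Then $|b^{(j)}|\lesssim2^{-j/2}$ on $\cA$, and $b^{(j)}$ is supported in a fixed compact subset of $\{r>0\}$ there. So \eqref{offaxis} gives
\begin{equation}\label{finite}
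|||\,\rho^{-2}|b|+|b|^p+|b||v|^{p-1}+|b|^{p-1}|v|\,|||<\infty .
\end{equation}

\noindent$\bullet$ {\it Construction of the periodic profile.}
Take $P_0\in C_c^\infty(0,1)$ with $\int P_0=0$ and $\int f(P_0)=\pm1$. For large $h$, let $P$ be the periodic extension of $hP_0(h^p\theta)$. Writing $\langle\cdot\rangle$ for the mean in $\theta$, we have
$$
\langle P\rangle=0,\quad\langle f(P)\rangle=\pm1,\quad\langle|P|\rangle\lesssim h^{1-p},\quad\langle|P|^{p-1}\rangle\lesssim h^{-1}.
$$
Define
$$
H[v](t,x,\theta)=(\Box a)P(\theta)+f(v+aP(\theta))-f(v).
$$
For all $p>1$ we have $|f(v+z)-f(v)-f(z)|\lesssim|z||v|^{p-1}+|z|^{p-1}|v|$. Therefore
$$
|\langle H[v]\rangle-g_0|\lesssim h^{1-p}a|v|^{p-1}+h^{-1}a^{p-1}|v| .
$$
By \eqref{finite}, we can fix $h$ such that $|||\langle H\rangle-g_0|||\le\eps/3$.

\noindent$\bullet$ {\it Construction of the correctors.}
Let $\tilde H=H-\langle H\rangle$. By \eqref{decay} and \eqref{finite}, $|||\tilde H|||<\infty$. So the part of $\tilde H$ outside a large compact set $K\subset\overline\cT$ is as small as we wish. By \eqref{offaxis} and Vitali's theorem, $v\mapsto\tilde H[v]$ is continuous from the compact space $X_B$ to $L^m(K;C(\T))$. Hence there are a finite continuous partition of unity $(\psi_i)$ on $X_B$, and functions $H_i\in C_c^\infty((\cT\cap\{t>0\})\times\T)$ with $\langle H_i\rangle=0$, such that
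$$
|||\tilde H[v]-\textstyle\sum_i\psi_i(v)H_i|||\le\eps/3 .
$$
Let $C_i(t,x,\theta)$ be the periodic solution of $L\partial_\theta C_i=H_i$ with zero mean which vanishes near $t=0$. It is obtained by integrating $\frac12J\partial_\theta^{-1}H_i$ along the rays and dividing by $J$. It satisfies \eqref{decay} uniformly in $\theta$. Put
$$
z[v]=aP(\lambda s)+\lambda^{-1}\sum_i\psi_i(v)C_i(t,x,\lambda s).
$$
By \eqref{wkb}, the error $e[v]=\Box z[v]+f(v+z[v])-f(v)-g_0$ is the value at $\theta=\lambda s$ of
$$
\Big(H[v]-g_0-\sum_i\psi_iH_i\Big)+\lambda^{-1}\sum_i\psi_i\Box C_i+\big(f(v+z[v])-f(v+aP)\big).
$$
The last two terms are $O(\lambda^{-1})$ in $|||\cdot|||$, by \eqref{finite}. We fix $\lambda$ so large that $|||e|||\le\eps$ and $|z[v]-z[v']|\le\eps\rho^{-\alpha}$.

\noindent$\bullet$ {\it Construction of $Z$.}
Set $Z[v]=\sum_{k\in\Z}\big(z[v^{(k)}]\big)^{(-k)}$. The terms have disjoint supports. This gives (Z3), and shows that the function in (Z4) equals $\sum_k(e[v^{(k)}])^{[-k]}$. Its norm in $Y$ is at most $|||e|||\le\eps$.

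The functions $z[v]$ lie in a bounded subset of a fixed finite dimensional space of smooth functions, and their energy is bounded in time by \eqref{decay}. Their Cauchy data are those of $aP(\lambda s)$. These are independent of $v$ and compactly supported in $\{r>0\}$. The $k$-th term of $Z[v]$ is supported in $\{\rho\gtrsim2^k\}$, has energy $O(2^{2k\gamma})$, and is $O\big((2^k/\rho)^{1/2}\rho^{-\alpha}\big)$. Since $\gamma>0$, (Z1) and (Z2) follow by summation.
\end{proof}

\subsection{Density of the forces}
One ray can be regarded as issued from many different points $y_0$. The resulting beams spread at different rates, and this lets us localize the force along the ray.

\begin{lem}\label{dense}
The functions $a^p$, for all tubes and all amplitudes, span a dense subspace of $Y_*$.
\end{lem}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that $\phi=0$ whenever $\phi$ is symmetric, $\int|\phi G|\lesssim\|G\|_*$ for all $G$, and $\int\phi\,a^p=0$ for all amplitudes. On a tube, $dx=cJ^2ds\,d\omega$. As $A\ge0$ is arbitrary, $\int_0^\infty\phi J^{2-p}dt=0$ along almost every ray of the tube. We now vary $y_0$ and use Fubini's theorem. For almost every admissible $(y,\omega)$ and almost every $s>0$,
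\begin{equation}\label{stieltjes}
\int_0^\infty\frac{\psi(t)\,dt}{(t+s)^\kappa}=0,\qquad\psi(t)=\big(r^{(d-d_0)(1-\frac p2)}\phi\big)(t,y+t\omega),
\end{equation}
where $\kappa=(d_0-1)(\frac p2-1)$ and the integral converges absolutely.

\noindent$\bullet$ {\it Case $p\ne2$.} Here $\kappa\ne0$ and $\kappa+1=p/2>0$. By continuity, \eqref{stieltjes} holds for all $s>0$. Differentiating in $s$, we obtain
$$
0=\Gamma(\kappa+1)\int_0^\infty\frac{\psi(t)\,dt}{(t+s)^{\kappa+1}}=\int_0^\infty\tau^\kappa e^{-s\tau}\int_0^\infty e^{-t\tau}\psi(t)\,dt\,d\tau .
$$
The injectivity of the Laplace transform, used twice, gives $\psi=0$. Every point with $r>0$ lies on an open set of admissible rays, with $\omega$ nearly parallel to the axis. Hence $\phi=0$.

\noindent$\bullet$ {\it Case $p=2$.} Now $\kappa=0$, so $\phi$ has zero integral along almost every ray. Testing with $G=1_{2^j\cA}$ gives $\int_{\rho<R}|\phi|\lesssim R^4$, as $\alpha=2$. Let $\hat b\in C_c^\infty(\{|\xi|>R\})$ and $\hat k\in C_c^\infty(-R,R)$. Define a function $\Psi(x,\omega)$, of Schwartz class in $x$, by
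$$
\hat\Psi(\xi,\omega)=\hat b(\xi)\,|\xi|\,\hat k(-\omega\cdot\xi)\big(1-(\omega\cdot\xi)^2/|\xi|^2\big)^{\frac{3-d}2}.
$$
Integrating in $\omega$ on the Fourier side, we find $\int\Psi(x-t\omega,\omega)\,d\omega=c\,k(t)b(x)$ with $c\ne0$. Also $\int|\Psi(x-t\omega,\omega)|\,d\omega\lesssim(1+\rho)^{1-d}$, and $d-1>4$. So Fubini's theorem gives $\iint\phi\,k(t)b(x)=0$.

The tempered function $t\mapsto\int\phi\,b\,dx$ is thus supported in $t\ge0$, and its Fourier transform vanishes on $(-R,R)$. That transform is the boundary value of a holomorphic function, so it vanishes identically. As $R>0$ is arbitrary, $\phi$ is a polynomial in $x$. The bound $\int_{\rho<R}|\phi|\lesssim R^4=o(R^d)$ forces $\phi=0$.
\end{proof}

\subsection{Proof of Proposition \ref{real}}
The realizable forces clearly form a closed subset of $Y$. This set is stable under addition. Indeed, let $Z_1$ realize $g_1$ with parameters $(B,\eps/2)$. The map $v\mapsto v+Z_1[v]$ is continuous from $X_B$ to some $X_{B'}$. If $Z_2$ realizes $g_2$ with parameters $(B',\eps/2)$, then
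$$
Z[v]=Z_1[v]+Z_2\big[v+Z_1[v]\big]
$$
realizes $g_1+g_2$. The linear map $g_0\mapsto\sum_kg_0^{[k]}$ is bounded from $Y_*$ to $Y$, and it sends $g1_\cA$ to $g$. Lemmas \ref{beam} and \ref{dense} complete the proof. \qed

\section{Energy regularity data}

From now on, $\bar v$ is given by Lemma \ref{ode} and
$$
g=-\Box\bar v-f(\bar v).
$$
By Proposition \ref{real}, $g$ is realizable.

\subsection{The forced problem}
Let $\chi\in C_c^\infty(\{|x|<3\})$ be radial and equal to $1$ for $|x|\le2$, and put
$$
\ell(w)=\int\chi(x)w(1,x)\,dx .
$$
Fix $\Phi\in C_c^\infty(\{t>\frac12,\ |x|<t\})$, radial in $x$, with $\ell(\Phi)=1$. For $n\ge1$ let $t_n=2^{-n}$ and $D_n=[t_n,1]\times\{|x|\le n\}$. Let $M\ge C_0t_n^{-\alpha}$, where $C_0=1+\sup t^\alpha\bar v$, and set
$$
h(w)=f_M(\bar v+w)-f(\bar v).
$$
Let $\mathcal K_n$ be the set of forces $G$ supported in $D_n$ with $\|G\|_Y\le\eps$. For $|c|\le\delta$ and $G\in\mathcal K_n$, we define $w=w(c,G)$, with $(w,\partial_tw)$ continuous in $H^1\times L^2$, by
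\begin{equation}\label{aux}
\begin{cases}
w=(-1)^nc\,\Phi^{(n)}&\mbox{for }t\le t_n,\\
\Box w+h(w)=G&\mbox{for }t_n<t<1,\\
\Box w=0&\mbox{for }t>1.
\end{cases}
\end{equation}
The unstable mode is measured by the numbers
$$
c_j=(-1)^j\ell(w^{(j)}),\qquad-n\le j\le0 .
$$
Note that $c_{-n}=c$ and $c_0=\ell(w)$.

\begin{prop}\label{apriori}
There are $\delta_0,\kappa_0,C_1>0$, independent of $n$ and $M$, with the following property. Let $\delta\le\delta_0$, $\eps\le\kappa_0\delta$ and $-n\le j\le-1$. If $|c_i|\le\delta$ for $-n\le i\le j$, then
$$
|c_{j+1}-\sqrt2\,c_j|\le\delta/4 .
$$
If moreover $j=-1$, then $\|w\|_X\le C_1\delta$.
\end{prop}

\begin{proof}
We may assume $\eps\le\delta$. We work on $t_n\le t\le T$, with $T\le2^{j+1}$.

\noindent$\bullet$ {\it Pointwise bounds.}
Put $q=h(w)-f'(\bar v)w$, $\cF=\int_0^wh\ge0$ and $e=\frac12|\nabla_{t,x}w|^2+\cF$. Then
\begin{equation}\label{rel}
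\partial_te-{\rm div}(\partial_tw\nabla w)=G\,\partial_tw+q\,\partial_t\bar v .
\end{equation}
With $\vartheta=\min(1,p-1)$, we claim that for every $\eta>0$,
\begin{equation}\label{point}
|q\,\partial_t\bar v|\le\eta\,t^{-1}\cF+C_\eta t^{-3}w^2,\qquad|q|\lesssim t^{\alpha\vartheta-2}|w|^{1+\vartheta}+t^\alpha\cF .
\end{equation}
By scaling we may take $t=1$ and $M\ge C_0$. If $|w|\ge K\ge4C_0$, then $\cF\gtrsim w^2f_M'(w)$ and $|q|\lesssim|w|f_M'(w)$, so $|q|\lesssim\cF/K$. If $|w|\le K$, then $|q|\le C_K|w|^{1+\vartheta}$, and for $p<2$ also $|q|\lesssim\bar v^{p-2}w^2$. Together with Lemma \ref{ode}, 1), this proves \eqref{point}.

\noindent$\bullet$ {\it Energy estimates.}
Set
\begin{gather*}
\cN=\delta+\sup_{t_n\le t\le T}\ \sup_{R>t}R^{-\gamma}\Big(\int_{|x|<R-t}e\,dx\Big)^{1/2},\\
\cM=\sup_{t_n\le t\le T}t^{-\gamma-1}\|w(t)\|_{L^2(|x|<8t)} .
\end{gather*}
The quantity $\cN$ is continuous in $T$, and it is $O(\delta)$ at $T=t_n$. Integrating $\partial_tw$ in time gives $\|w(t)\|_{L^2(|x|<R-t)}\lesssim tR^\gamma\cN$.

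Integrate \eqref{rel} over the cone $\{\rho<R\}$, where the lateral flux is nonnegative. By \eqref{L1L2}, \eqref{point} and $\gamma>0$,
$$
\cN^2\le C(\delta^2+\eps\cN+\eta\cN^2)+C_\eta\cM^2 .
$$
Choosing $\eta$ small, we get
\begin{equation}\label{NM}
\cN\lesssim\delta+\cM .
\end{equation}

Outside the light cone there is a better bound. Let $2t\le|x_0|\le8t$, and consider the cone $\{(t',x):t'\ge t_n,\ |x-x_0|<\frac34|x_0|-t'\}$. The data of $w$ vanish on its base. In this cone $\rho\approx|x_0|$, and $\bar v$ vanishes unless $t'\approx|x_0|$. Gronwall's lemma applied to the integral of $e+|x_0|^{-2}w^2$, followed by a finite covering, gives
\begin{equation}\label{ext}
\big\||\nabla_{t,x}w(t)|+t^{-1}|w(t)|\big\|_{L^2(2t\le|x|\le8t)}\lesssim\eps\,t^\gamma .
\end{equation}

\noindent$\bullet$ {\it Low frequencies.}
The function $\tilde w=\chi(x/t)w$ solves
$$
\Box\tilde w+V(t)\tilde w=S:=\chi(x/t)(G-q)+[\Box,\chi(x/t)]w .
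$$
Extend $S$ by zero for $t<t_n$. By \eqref{point} and \eqref{ext},
\begin{equation}\label{source}
\int_{t/2}^t\|S(s)\|_{L^1}\,ds\lesssim\Sigma\,t^{d-\alpha-1},\qquad\Sigma:=\eps+\cN^{1+\vartheta}+\cN^2 .
\end{equation}
Let $\hat w(t,\xi)$ be the spatial Fourier transform of $\tilde w$, and $I(t)=\hat w(t,0)$. Then $I''+VI=\hat S(t,0)$. The Wronskians $W_\pm=\phi_\pm I'-\phi_\pm'I$ satisfy
$$
W_\pm'=\phi_\pm\hat S(t,0),\qquad I=\phi_+W_--\phi_-W_+ .
$$
Lemma \ref{ode} gives $c_i=2^{i/2}W_-(2^i)$, $|\phi_+|\lesssim t^\mu$ and $|\phi_-|\lesssim t^{1-\mu}$. Since $\mu=d-\alpha+\frac12$, \eqref{source} yields, when $T=2^{j+1}$,
\begin{equation}\label{step}
|c_{j+1}-\sqrt2\,c_j|\lesssim\Sigma .
\end{equation}
For every $T\le2^{j+1}$, the hypothesis on the $c_i$ gives $|W_-|\lesssim(\delta+\Sigma)t^{-1/2}$. Integration from $t_n$ gives $|W_+|\lesssim(\delta+\Sigma)t^{\mu+d-\alpha-1}$. Therefore
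$$
|I(t)|\lesssim(\delta+\Sigma)t^{d-\alpha}.
$$

Next, $z=\hat w(t,\xi)-I(t)$ solves
$$
z''+Vz=\hat S(t,\xi)-\hat S(t,0)-|\xi|^2\hat w,
$$
with $|z(t_n)|+t_n|z'(t_n)|\lesssim\delta|\xi|t_n^{\mu+1/2}$. We have $|\hat S(t,\xi)-\hat S(t,0)|\le3t|\xi|\,\|S(t)\|_{L^1}$. The Green function of $\partial_t^2+V$ is $O(t^\mu s^{1-\mu})$ for $s\le t$. Thanks to the extra factor $t|\xi|$, the dyadic sum in Duhamel's formula converges at small times. We find that $U(t)=t^{\alpha-d}|\hat w(t,\xi)|$ obeys
$$
U(t)\lesssim(1+t|\xi|)(\delta+\Sigma)+|\xi|^2\int_{t_n}^t(ts)^{1/2}U(s)\,ds .
$$
By Gronwall's lemma, $U(t)\le C_K(\delta+\Sigma)$ when $t|\xi|\le K$. For $t|\xi|\ge K$ we use $\|\nabla\tilde w(t)\|_{L^2}\lesssim t^\gamma\cN$. Plancherel's theorem and \eqref{ext} then give
$$
\cM\le C_K(\delta+\Sigma)+CK^{-1}\cN .
$$

\noindent$\bullet$ {\it Conclusion.}
We insert this in \eqref{NM} and fix $K$ large, to obtain $\cN\lesssim\delta+\cN^{1+\vartheta}+\cN^2$. If $\delta_0$ is small, continuity in $T$ gives $\cN\lesssim\delta$ up to $T=2^{j+1}$. Hence $\Sigma\lesssim(\kappa_0+\delta_0^\vartheta)\delta$, and \eqref{step} proves the first claim. If $j=-1$, the bound on $\cN$ controls the norm of $w$ in $X$ for $t_n\le t\le1$. The ranges $t\le t_n$ and $t\ge1$ follow from \eqref{aux} and the linear energy inequality.
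\end{proof}

\subsection{Proof of Theorem \ref{main}}\quad

\noindent$\bullet$ {\it Construction of $\varphi$.}
Fix $\delta\le\min(\delta_0,1/C_1)$, and let $B=\|\bar v\|_X+1$. Fix $\eps\le\kappa_0\delta$ with $\eps\|\chi\|_{L^1}\le\delta/4$. Let $Z$ and $\varphi$ realize $g$ with parameters $(B,\eps/2)$. By (Z3),
\begin{equation}\label{ellZ}
|\ell(Z[v]-Z[\bar v])|\le\delta/4\qquad\mbox{for }v\in X_B .
\end{equation}
For each $n$, put
$$
\mathcal R_n[v]=1_{D_n}\big(\Box Z[v]+f_M(v+Z[v])-f_M(v)-g\big).
$$
Replacing $f_M$ by $f$ changes this function by at most
$$
C\,1_{D_n}|Z[v]|\,(|v|+|Z[v]|)^{p-1}\,1_{|v|+|Z[v]|>M}.
$$
By (Z1) and \eqref{offaxis}, this tends to zero in $L^m$ as $M\to\infty$, uniformly on $X_B$. In view of (Z4), we can fix $M=M_n\ge C_0t_n^{-\alpha}$ such that $\mathcal R_n$ maps $X_B$ into $\mathcal K_n$.

We give $\mathcal K_n$ the weak topology of $L^m(D_n)$, for which it is convex, compact and metrizable. The map $\mathcal R_n$ is continuous, since it is bounded and, by (Z1), continuous in the sense of distributions.

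\noindent$\bullet$ {\it Construction of $u_n$.}
We use a shooting argument of Wa\.zewski type. As $h$ is Lipschitz, the energy estimate, compactness and uniqueness show that $w(c,G)\in L^2_{\rm loc}$ and the numbers $c_j$ depend continuously on $(c,G)\in[-\delta,\delta]\times\mathcal K_n$.

Define $\psi(c,G)=c_0$ if $|c_j|<\delta$ for all $j$. Otherwise let $\psi(c,G)=\delta\,{\rm sign}\,c_j$, where $j$ is the first index with $|c_j|\ge\delta$. The function $\psi$ is continuous. The only case to check is that of a first index $j<0$ with $c_j=\pm\delta$. There Proposition \ref{apriori} gives $\pm c_{j+1}>\delta$, so $\psi=\pm\delta$ at all nearby points. Note also that $\psi(\pm\delta,G)=\pm\delta$. Set
$$
v(c,G)=\bar v+\min\big(1,\,2-2|\psi|/\delta\big)\,w(c,G).
$$
If $|\psi|<\delta$, then $\|w\|_X\le1$ by Proposition \ref{apriori}. So $v$ is a continuous map into $X_B$.

Let $|b|\le\delta/4$, and let $\Pi$ be the projection of $\R$ onto $[-\delta,\delta]$. Write $b'=b-\ell(Z[v]-Z[\bar v])$, so that $|b'|\le\delta/2$ by \eqref{ellZ}. By the Schauder--Tychonoff theorem, the map
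$$
(c,G)\longmapsto\big(\Pi(c-\psi+b'),\,-\mathcal R_n[v]\big)
$$
has a fixed point. At this point $c\ne\pm\delta$, since otherwise the first component would equal $b'$. Hence $\psi=b'$. It follows that $v=\bar v+w$ and $\ell(w)=b'$.

Put $u_n=v+Z[v]$. In $D_n$ we have $\Box v+f_{M_n}(v)=G-g$ and $G=-\mathcal R_n[v]$. Therefore
\begin{equation}\label{un}
\Box u_n+f_{M_n}(u_n)=0\ \mbox{ in }D_n,\qquad\ell(u_n)=b+\ell(\bar v+Z[\bar v]).
\end{equation}
At time $t_n$, the data of $\bar v+w$ are supported in $\{|x|\le8t_n\}$ and have energy $O(t_n^{2\gamma})$. Together with (Z2), this shows that
\begin{equation}\label{data}
(u_n,\partial_tu_n)(t_n)\longrightarrow\varphi\quad\mbox{in }\cE_{\rm loc}.
\end{equation}
The limit does not depend on $b$.

\noindent$\bullet$ {\it Passage to the limit.}
Let $(u_0,u_1)$ and $T$ be as in the theorem. The equation and $\varphi$ are invariant under dyadic scaling. So we may assume that $T\ge1$ and that $(u_0,u_1)=\varphi$ for $|x|\le6$. Take $\zeta_0\in C_c^\infty(\{|x|<6\})$ equal to $1$ for $|x|\le5$. Let $\tilde u_n$ be the global solution of $\Box u+f_{M_n}(u)=0$ whose data at time $t_n$ are
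$$
(u_0,u_1)+\zeta_0\big((u_n,\partial_tu_n)(t_n)-\varphi\big).
$$
For large $n$, finite speed of propagation gives $\tilde u_n=u_n$ on $\{t_n\le t\le1,\ \rho\le5\}$. By \eqref{data} and Lemma \ref{compact}, a subsequence converges to a weak solution $u_b$ with data $(u_0,u_1)$. By \eqref{un},
$$
\ell(u_b)=b+\ell(\bar v+Z[\bar v]).
$$
So the solutions $u_b$, $|b|\le\delta/4$, are pairwise distinct at $t=1$. By weak continuity they are pairwise distinct on $[0,1)$. \qed

\subsection{Proof of Theorem \ref{strong}}
We keep the construction above, with $m$ and $\sigma$ as in \eqref{sigma}. We show that the solutions have the required properties if $\delta$ was fixed small enough.

\noindent$\bullet$ {\it A pointwise bound.}
Let $w$ correspond to the fixed point, so that $\|w\|_X\le C_1\delta\le1$. For $0<\eta<1$, let $\Gamma=\{t_n<t<1,\ r<\eta\rho\}$. We have $|h(w)|\lesssim\rho^{-2}|w|+|w|^p$. By the two dimensional Sobolev inequality on $\{r\ge\eta\rho\}$, for $t<1$ the function $w$ solves
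$$
w=\Box^{-1}\big(G_1-1_\Gamma h(w)\big),\qquad\mbox{with }\|G_1\|_Y\le C_\eta\delta .
$$
If $|\tilde w|\le\Theta$, then $|h(\tilde w)|\lesssim\rho^{-\alpha-2}(\rho/r)^{p\beta}$, and so $\|1_\Gamma h(\tilde w)\|_{m,\sigma}\lesssim\eta^{\sigma-p\beta}$. Choose first $\eta$ and then $\delta$ small. These choices do not depend on $Z$, $n$ or $M$. By Lemma \ref{kernel}, the map $\tilde w\mapsto\Box^{-1}(G_1-1_\Gamma h(\tilde w))$ then preserves the bound $|\tilde w|\le\Theta$. As $h$ is Lipschitz, its iterates starting from $0$ converge to $w$ in $L^2$ on $\{t<1\}$. Hence $|w|\le\Theta$, and by (Z1),
\begin{equation}\label{Theta}
|u_n|\lesssim\Theta\quad\mbox{for }t<1,\ \mbox{uniformly in }n .
\end{equation}

\noindent$\bullet$ {\it Localization.}
After a dyadic rescaling we may assume that $\zeta=1$ for $|x|\le R$, with $R$ as large as we wish. The time $1$ then corresponds to an arbitrarily small time $T$ in the original variables. This time we let $\tilde u_n$ have the data $\zeta\,(u_n,\partial_tu_n)(t_n)$. As before, we obtain pairwise distinct weak solutions $u=u_b$. They are symmetric, and compactly supported for $t\le1$. By \eqref{Theta},
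\begin{equation}\label{inner}
|u|\lesssim\Theta\quad\mbox{on }\{t<1,\ \rho<R\}.
\end{equation}
The data of $\tilde u_n$ are supported in $\{r\ge|x|/C\}\cup\{|x|\le8t_n\}$. If $R$ is large, $u$ therefore vanishes near the axis in $\{t<1,\ \rho>R/2\}$. In that region $f(u)\in L^m$, by the two dimensional Sobolev inequality.

\noindent$\bullet$ {\it Boundedness for $d=3$.}
Write $u=u_{\rm lin}-\Box^{-1}f(u)$. Since $\alpha+1<2$, Kirchhoff's formula gives $|u_{\rm lin}|\lesssim\rho^{-\alpha}$. By the previous step, $\|1_{t<1}f(u)\|_{m,\sigma}<\infty$. So Lemma \ref{kernel} gives $|u|\lesssim\Theta$ on the whole of $\{t<1\}$. Then $\|1_{t<1}f(u)\|_{\infty,\sigma}<\infty$, and the second part of the lemma gives \eqref{typeI}.

\noindent$\bullet$ {\it Conservation of energy.}
Wherever $f(u)\in L^2_{\rm loc}$, the linear theory gives strong continuity in time and the local energy identity. For $0<t<1$, this covers all points if $d=3$, and the region $\rho>R/2$ if $d\ge4$. In the remaining region we apply Lemma \ref{conserv}. Its hypothesis holds by \eqref{inner}, because \eqref{sigma} implies $(p-1)\beta<2$.

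Hence $(u,\partial_tu)\in C((0,1);\cE)$, and $E(u(t))$ is constant on $(0,1)$. This constant is at most $E(u(0))$ by the energy inequality, and at least $E(u(0))$ by weak lower semicontinuity. Weak convergence together with convergence of the energy gives strong continuity at $t=0$. \qed

\end{document}
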